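\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\meas}{meas}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Sums of two squares and circles with arbitrary centres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D(R,\alpha)$ be the number of lattice points in the disc of radius $R$ and centre $\alpha$, minus its area. Hardy's conjecture asserts that $D(R,0)=O(R^{1/2+\eps})$. We prove the essentially sharp estimate
\[
\sum_{n\le T}\ \sup_{n\le R\le n+1}\ \sup_{\alpha\in\R^2}|D(R,\alpha)|^6\ll T^{4+\eps}.
\]
Hence, for almost all integers $n$, the conjectured bound holds for every circle whose radius lies in $[n,n+1]$, wherever its centre may be. We also show that $R^{-1/2}\sup_\alpha|D(R,\alpha)|$ has a limiting distribution and moments of every order less than $8$. For almost all $R$, all annuli of radius $R$ and width $R^{-3/5+\eps}$ are shown to contain the expected number of lattice points. The results hold for every smooth convex curve of positive curvature.
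\end{abstract}

\maketitle

\section{Introduction}

Much of what is known about the circle problem comes from expanding its error term in Bessel functions. Berndt, Dixit, Kim and Zaharescu \cite{bdkz} describe the history of such expansions and of the summation formulas behind them. The question that gave rise to these formulas, the true size of the error term, remains open. In this paper we show that the conjectured size is correct for all circles in the plane whose radii avoid a sparse set of unit intervals.

Let $r_2(n)$ be the number of representations of $n$ as a sum of two squares, let $J_1$ be the ordinary Bessel function of order $1$, and put $e(t)=e^{2\pi it}$. Hardy's identity \cite{hardy} states that, for non-integral $x>0$,
\begin{equation}\label{hardyid}
\sum_{0\le n\le x}r_2(n)-\pi x=\sqrt x\sum_{n=1}^\infty\frac{r_2(n)}{\sqrt n}J_1(2\pi\sqrt{nx}).
\end{equation}
Write $x=R^2$. Hardy's conjecture is that \eqref{hardyid} is $O(R^{1/2+\eps})$ for every $\eps>0$. Hardy showed that $\eps$ cannot be omitted; see Lamzouri \cite{lam} for the strongest result of this kind. Sierpi\'nski's exponent $2/3$ was lowered to $131/208$ by Huxley \cite{hux03}, further by Li and Yang \cite{ly}, and recently to $209/335=0.6238\ldots$ by Cen, Gao, Zhang and Zhang \cite{cgzz}.

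Kendall \cite{kendall} allowed the centre to move. For $\alpha\in\R^2$, let
\[
A(R,\alpha):=\#\{m\in\Z^2:|m-\alpha|\le R\},\qquad D(R,\alpha):=A(R,\alpha)-\pi R^2 .
\]
As a function of $\alpha$, $D$ has the Fourier series
\begin{equation}\label{kendallid}
R\sum_{n=1}^\infty\frac{r_2(n;\alpha)}{\sqrt n}J_1(2\pi R\sqrt n),\qquad
r_2(n;\alpha):=\sum_{v\in\Z^2,\ |v|^2=n}e(\alpha\cdot v),
\end{equation}
and Kendall deduced that its mean square is $O(R)$. The higher moments below are due to Huxley \cite{hux14} and to Colzani, Gariboldi and Gigante \cite{cgg}, respectively.

\begin{theorem}\label{old}
For $R\ge2$,
\[
\int_{[0,1]^2}|D(R,\alpha)|^4\,d\alpha\ll R^2\log R,\qquad
\int_R^{R+1}\!\!\int_{[0,1]^2}|D(r,\alpha)|^6\,d\alpha\,dr\ll R^3\log^4R .
\]
\end{theorem}

One may instead fix the centre and vary the radius. Then $R^{-1/2}D(R,\alpha)$ has a limiting distribution. This was proved by Heath-Brown \cite{hb} for $\alpha=0$, by Bleher, Cheng, Dyson and Lebowitz \cite{bcdl} for each $\alpha$, and by Bleher \cite{bleher} for smooth convex curves.

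None of these results controls
\[
D^*(R):=\max_{\alpha\in\R^2}|D(R,\alpha)|
\]
at the conjectured level. They leave open the possibility that every radius has a small set of centres for which the error term is as large as $R^{3/5}$, say. We do not know of a published bound for $D^*(R)$, even for typical $R$, that improves on those valid for all $R$.

Our proofs apply to any \emph{oval} $\Omega$, that is, to any compact convex planar set that has the origin in its interior and a $C^\infty$ boundary of positive curvature. Let $|\Omega|$ be its area, and define
\[
|y|_\Omega:=\min\{r\ge0:y\in r\Omega\},\qquad h(v):=\max_{y\in\Omega}v\cdot y .
\]
From now on,
\[
A(R,\alpha):=\#\{m\in\Z^2:|m-\alpha|_\Omega\le R\},\qquad D(R,\alpha):=A(R,\alpha)-|\Omega|R^2,
\]
and $D^*$ is defined as before. For the unit disc, $|y|_\Omega=|y|$ and $h(v)=|v|$.

A \emph{weight} is a smooth function $w$ on $\R^2$ supported in $\frac12\le|v|\le2$. For $N\ge1$ and $z=(R,\alpha)\in\R^3$, put
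\begin{equation}\label{FN}
F_N(z):=N^{-3/2}\sum_{v\in\Z^2}w(v/N)\,e\bigl(Rh(v)+\alpha\cdot v\bigr).
\end{equation}
These sums model the dyadic blocks of \eqref{kendallid}, divided by $\sqrt R$. Throughout, $T$ is large. Implied constants may depend on $\Omega$, on fixed parameters such as $\eps$, and on bounds for the derivatives of $w$. Our principal tool is the following large values theorem.

\begin{theorem}\label{cover}
Let $\eps>0$, $1\le N\le T^{2/3}$ and $V\ge1/N$. The set of $z\in[T,2T]\times[0,1]^2$ with $|F_N(z)|\ge V$ can be covered by
\[
O\bigl(TN^{\eps}(V^{-6}+N^6T^{-3})\bigr)
\]
balls of radius $1/N$.
\end{theorem}

From it we derive the main result of this paper.

\begin{theorem}\label{main}
For every oval and every $\eps>0$,
\begin{equation}\label{maineq}
\sum_{1\le n\le T}\ \sup_{n\le R\le n+1}D^*(R)^6\ll T^{4+\eps}.
\end{equation}
\end{theorem}

Thus, on average over unit intervals, both integrals in the sixth moment of Theorem \ref{old} can be replaced by suprema at a cost of $T^\eps$. A single term of \eqref{maineq} recovers Sierpi\'nski's exponent, and the whole sum gives Hardy's.

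\begin{corollary}\label{cor}
Let $0<\eps<\frac16$. For all but $O(T^{1-5\eps})$ positive integers $n\le T$,
\[
|D(R,\alpha)|\le R^{1/2+\eps}\qquad\text{for all }R\in[n,n+1]\text{ and all }\alpha\in\R^2 .
\]
In particular, the bound holds simultaneously for all centres for almost all integer radii, and for almost all prime radii.
\end{corollary}

If the exceptional radii are measured by length, then $\eps$ can be removed from the exponent.

\begin{theorem}\label{dist}
For $V\ge1$ and $\eps>0$,
\begin{equation}\label{tail}
\meas\{R\in[T,2T]:D^*(R)>V\sqrt T\}\ll TV^{-8+\eps}.
\end{equation}
There is a random continuous function $\mathcal G$ on $\R^2/\Z^2$ such that, if $R$ is uniformly distributed in $[1,T]$ and $T\to\infty$, then
\[
R^{-1/2}\Bigl(\max_\alpha D(R,\alpha),\ \min_\alpha D(R,\alpha)\Bigr)\longrightarrow(\max\mathcal G,\ \min\mathcal G)
\]
in distribution. For $0<p<8$,
\begin{equation}\label{mom}
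\lim_{T\to\infty}\frac1T\int_1^T\Bigl(\frac{D^*(R)}{\sqrt R}\Bigr)^pdR=\mathbb E\max|\mathcal G|^p\in(0,\infty).
\end{equation}
\end{theorem}

The case $p=6$ of \eqref{mom} shows that the exponent $4$ in \eqref{maineq} is best possible. For the disc, $\mathcal G$ is given explicitly in \eqref{Gdisc}.

The elementary argument of Bambah and Chowla \cite{bc} shows that every circle of radius $R$ passes within $O(R^{-1/2})$ of a lattice point. For almost all radii, we obtain an asymptotic formula in much thinner annuli.

\begin{theorem}\label{ann}
Fix $0<\beta<\frac35$, and let $T^{-3/5+\beta}\le\Delta\le1$. For all $R\in[T,2T]$ outside a set of measure $O(T^{1-\beta/2})$, and for all $\alpha\in\R^2$,
\[
A(R+\Delta,\alpha)-A(R,\alpha)=2|\Omega|R\Delta\bigl(1+O(T^{-\beta/3})\bigr).
\]
\end{theorem}

The frequencies $(h(v),v)$ in \eqref{FN} lie on a cone, and our one deep input is the decoupling theorem of Bourgain and Demeter \cite{bd}. Inequalities for the cone have already been applied to the first spacing problem of the Bombieri--Iwaniec method, by Bourgain and Watt \cite{bw} and in \cite{ly,cgzz}. Applied directly to \eqref{FN}, decoupling gives the right sixth moment for $N\le T^{1/3}$, whereas Theorem \ref{main} requires $N$ as large as $T^{1/2}$.

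We therefore use a version of the refined decoupling inequality of Guth, Iosevich, Ou and Wang \cite{giow}. That inequality was extended to cones in \cite{harris} and \cite{ggghmw}, and a formulation involving the square function appears in \cite{gmw}. The weighted version that we need is proved in Section \ref{sec3} by their induction on scales. We then bound the square function by the number of lattice points in a thin annulus. This number is not known pointwise to the required accuracy. However, if it is too large, then some $F_N$ is large at a coarser scale, where the square function is under control. The inequality thus bounds its own exceptional set.

Section \ref{sec2} contains preliminary results, and Section \ref{sec3} the weighted sixth moment. Theorem \ref{cover} is proved in Section \ref{sec4}, Theorem \ref{main} and its corollary in Section \ref{sec5}, and Theorems \ref{dist} and \ref{ann} in Section \ref{sec6}. Section \ref{sec7} describes what remains open.

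\section{Preliminary Results}\label{sec2}

We begin with a smoothed form of \eqref{kendallid}. Let $\varrho(v)$ be the radius of curvature of $\partial\Omega$ at the point with outer normal $v$. By a classical formula \cite{herz}, for $|v|\ge1$,
\begin{equation}\label{herz}
\int_\Omega e(v\cdot y)\,dy=\frac{\varrho(v)^{1/2}e(h(v)-\frac38)+\varrho(-v)^{1/2}e(\frac38-h(-v))}{2\pi|v|^{3/2}}+O(|v|^{-5/2}).
\end{equation}
For the disc, this is the asymptotic formula for $J_1$. Fix a smooth even function $\varphi\ge0$ of integral $1$, supported in $\Omega\cap(-\Omega)$, and put $A_\delta(R,\alpha):=\int A(R,\alpha+\delta y)\varphi(y)\,dy$. The triangle inequality gives
\begin{equation}\label{sand}
A_\delta(R-\delta,\alpha)\le A(R,\alpha)\le A_\delta(R+\delta,\alpha).
\end{equation}
By Poisson summation and \eqref{herz},
\begin{equation}\label{poisson}
A_\delta(R,\alpha)=|\Omega|R^2+R^{1/2}G_\delta(R,\alpha)+O(R^{-1/2}),
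\end{equation}
where
\[
G_\delta(R,\alpha):=\Re\sum_{v\ne0}c(v)\widehat\varphi(\delta v)e(Rh(v)+\alpha\cdot v),\qquad
c(v):=\frac{e(-\frac38)\varrho(v)^{1/2}}{\pi|v|^{3/2}} .
\]
Suppose that $1/T\le\delta\le1$, $T/2\le R\le4T$ and $|a|,|b|\le3$. Since $G_\delta\ll\delta^{-1/2}$, we have
\begin{equation}\label{shift}
A_\delta(R+a\delta,\alpha)=|\Omega|R^2+R^{1/2}G_\delta(R+a\delta,\alpha)+O(T\delta).
\end{equation}
Taking $\delta=T^{-1/3}$ in \eqref{sand} and \eqref{shift}, we obtain the classical bound
\begin{equation}\label{sier}
D^*(R)\ll T^{2/3}.
\end{equation}

Fix a real radial weight $\psi$ such that $\sum_N\psi(v/N)=1$ for $|v|\ge1$. Here and below, sums over $N$ run through $1,2,4,\dots$. For any fixed $\eta>0$, the rapid decay of $\widehat\varphi$ gives
\begin{align}
G_\delta(R+a\delta,\alpha)&=\Re\sum_{N\le T^\eta/\delta}F_N(z)+O(T^{-1}),\label{dy1}\\
G_\delta(R+a\delta,\alpha)-G_\delta(R+b\delta,\alpha)&=\Re\sum_{N\le T^\eta/\delta}N\delta\,F_N(z)+O(T^{-1}).\label{dy2}
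\end{align}
The weight in \eqref{dy1} is $w_a(v)=\psi(v)c(v)\widehat\varphi(N\delta v)e(aN\delta h(v))$, and that in \eqref{dy2} is $(w_a-w_b)/(N\delta)$. Neither depends on $z$, and each of their derivatives is bounded uniformly in $N$ and $\delta$.

Next we record the decoupling theorem for the cone in $\R^3$ \cite[Theorem 1.2]{bd}. The form below is obtained from it by a linear change of variables and a division into $O_C(1)$ pieces.

\begin{theorem}\label{BD}
Let $C\ge1$ and $\eta>0$, and let $K$ be a positive integer. Let $u_0,\dots,u_{K-1}$ be Schwartz functions on $\R^3$ such that $\widehat u_j$ is supported within distance $CK^{-2}$ of
\[
\{\sigma(1,\tau,\tau^2):C^{-1}\le\sigma\le C,\ |\tau-j/K|\le C/K\}.
\]
Then
\[
\Bigl\|\sum_ju_j\Bigr\|_6^6\ll_{C,\eta}K^\eta\Bigl(\sum_j\|u_j\|_6^2\Bigr)^3 .
\]
\end{theorem}

We also need a simple count.

\begin{lemma}\label{pairs}
For $X,E\ge1$, there are $O(EX^{2+\eta})$ pairs $v,v'\in\Z^2$ with $|v|,|v'|\le X$ and $|\det(v,v')|\le E$.
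\end{lemma}

\begin{proof}
Fix $j=v_1v_2'-v_2v_1'$. If $v_1v_2'\ne0$, we choose $v_2$ and $v_1'$ in $O(X^2)$ ways, and the divisor bound leaves $O(X^\eta)$ choices of $(v_1,v_2')$. If $v_1v_2'=0$, there are $O(X)$ choices of $(v_1,v_2')$, and $O(X)$ solutions of $v_2v_1'=-j$.
\end{proof}

Finally, we write
\[
\mathcal Z:=[T/2,4T]\times[0,1]^2,\qquad
\nu(z;\delta):=\#\bigl\{m\in\Z^2:\bigl||m-\alpha|_\Omega-R\bigr|\le\delta\bigr\}.
\]
A comparison of areas shows that $\nu(z;1)\ll T$ on $\mathcal Z$.

\section{A Weighted Sixth Moment}\label{sec3}

This section is devoted to the following estimate.

\begin{proposition}\label{six}
Let $0<\eps<1$. If $1\le N\le T^{1/3}$, then
\begin{equation}\label{six1}
\int_{\mathcal Z}|F_N(z)|^6\,dz\ll TN^{-3+\eps}.
\end{equation}
If $T^{1/3}<N\le T$, then
\begin{equation}\label{six2}
\int_{\mathcal Z}\frac{|F_N(z)|^6\,dz}{\bigl(1+NT^{-1}\nu(z;T^\eps/N)\bigr)^2}\ll T^{1+\eps}N^{-3}.
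\end{equation}
\end{proposition}

Rotations through right angles preserve $\Z^2$ and the class of ovals. After a partition of unity, we may therefore assume that $w$ is supported where $|v_2|\le\frac32v_1$. The vectors in \eqref{FN} are then $v=s(1,t)$, with $N/4\le s\le2N$ and $|t|\le\frac32$. The phase is $s\,p_z(t)$, where
\[
p_z(t):=R\gamma(t)+\alpha_1+\alpha_2t,\qquad\gamma(t):=h(1,t).
\]
The function $\gamma$ is smooth and positive, and $\gamma''(t)=\varrho(1,t)(1+t^2)^{-3/2}>0$.

Put $\eta=\eps/16$. Fix integers $k\ge3+2/\eta$ and $\ell\ge8k/\eta$, and let
\[
H:=\min(T,N^3),\qquad K:=\lfloor(HN)^{1/(2\ell)}\rfloor+1,\qquad Q:=K^\ell\asymp(HN)^{1/2}.
\]
Note that
\begin{equation}\label{Ksmall}
K^{10}\le K^{4k}\ll(HN)^{\eta/4}.
\end{equation}
For $2\le i\le\ell$, an interval of \emph{level} $i$ is an interval $I=[aK^{-i},(a+1)K^{-i})\subset[-2,2)$ with $a\in\Z$. Its left endpoint is $t_I$. The letter $\theta$ always denotes an interval of level $\ell$.

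Choose a smooth function $\zeta$, supported in $[-1,1]$, with $\sum_{a\in\Z}\zeta(t-a)=1$. Define
\[
f_\theta(z):=\sum_{v\in\Z^2}w(v/N)\,\zeta\bigl(Q(t-t_\theta)\bigr)e\bigl(s\,p_z(t)\bigr),\qquad
f_I:=\sum_{\theta\subset I}f_\theta .
\]
Then $f:=\sum_\theta f_\theta=N^{3/2}F_N$.

To each $I$ we attach a norm and an invertible linear map on $\R^3$,
\[
\|z\|_I:=N\sup_{t\in I}|p_z(t)|,\qquad
L_Iz:=N\bigl(p_z(t_I),\ |I|\,p_z'(t_I),\ \tfrac12|I|^2p_z''(t_I)\bigr).
\]
Let $x=L_Iz$. Since $p_z''=R\gamma''$, Taylor's formula gives
\begin{equation}\label{taylor}
Np_z(t_I+|I|\tau)=x_1+x_2\tau+x_3\,q_I(\tau),\qquad q_I(\tau)=\tau^2+O(|I|),
\end{equation}
for $|\tau|\le2$. The function $q_I$ is independent of $z$, has bounded derivatives, and satisfies $q_I''\asymp1$. Evaluating \eqref{taylor} at $\tau=0,\frac12,1$, we see that
\begin{equation}\label{norms}
|L_Iz|\asymp\|z\|_I,\qquad\text{and hence}\qquad|z|\ll N^{-1}|I|^{-2}\|z\|_I .
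\end{equation}

We form the square functions from maximal functions of Peetre's type \cite{peetre}:
\[
f_\theta^*(z):=\sup_{y\in\R^3}\frac{|f_\theta(z+y)|}{(1+K^{-2}\|y\|_\theta)^{2k}},\qquad
g_I:=\sum_{\theta\subset I}\bigl(1+(f_\theta^*)^2\bigr),\qquad
g:=\sum_\theta\bigl(1+(f_\theta^*)^2\bigr).
\]

\begin{lemma}\label{refined}
We have
\[
\int_{\mathcal Z}|f|^6g^{-2}\,dz\ll K^{10}Q^\eta\,TN^2 .
\]
\end{lemma}

\begin{proof}
Let $W(z)=(1+|z|/T)^{-4}$ and $\mathcal E(I)=\int_{\R^3}|f_I|^6g_I^{-2}W$. Let $I$ have level $i<\ell$, and let $I_0,\dots,I_{K-1}$ be its subintervals of level $i+1$, in order. We claim that
\begin{equation}\label{step}
\mathcal E(I)\ll K^\eta\sum_j\mathcal E(I_j).
\end{equation}

Fix a nonzero Schwartz function $\chi$ on $\R^3$ whose Fourier transform is supported in the unit ball, and put $\chi_I(z)=\chi(K^{-2}L_Iz)$. For $y\in\R^3$, let
\[
a(y)=\int|f_I(z)\chi_I(z-y)|^6\,dz,\qquad a_j(y)=\int|f_{I_j}(z)\chi_I(z-y)|^6\,dz .
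\]
By \eqref{taylor}, the frequencies of $f_{I_j}$ in the variable $x=L_Iz$ are of the form $(s/N)(1,\tau,q_I(\tau))$ with $|\tau-j/K|\le1/K$. Since $|I|\le K^{-2}$, Theorem \ref{BD} applies in this variable to the functions $f_{I_j}(z)\chi_I(z-y)$. As $g_I=\sum_jg_{I_j}$, that theorem and H\"older's inequality give
\begin{equation}\label{local}
a(y)\ll K^\eta\Bigl(\sum_ja_j(y)^{1/3}\Bigr)^3\le K^\eta g_I(y)^2\sum_j\frac{a_j(y)}{g_{I_j}(y)^2}.
\end{equation}

For $\theta\subset I$ we have $\|y\|_\theta\le\|y\|_I$, so that
\[
f_\theta^*(z+y)\le(1+K^{-2}\|y\|_I)^{2k}f_\theta^*(z).
\]
Also $|I|\ge K/Q$ and $Q^2\ll TN$, so \eqref{norms} gives $|y|/T\ll K^{-2}\|y\|_I$. Consequently, if $U$ is any one of the functions $g_I^{-2}W$ and $g_{I_j}^{-2}W$, then both $U(y)/U(z)$ and its reciprocal are $O\bigl((1+K^{-2}\|z-y\|_I)^{8k+4}\bigr)$. Since $\chi$ decays rapidly,
\[
\int|\chi_I(z-y)|^6U(y)\,dy\asymp U(z)\int|\chi_I|^6 .
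\]
We now multiply \eqref{local} by $g_I(y)^{-2}W(y)$, integrate over $y$, and cancel $\int|\chi_I|^6$. This proves \eqref{step}.

There are $4K^2$ intervals $I$ of level $2$, and $g\ge g_I$ for each of them. Moreover, $|f_\theta|^6g_\theta^{-2}\le|f_\theta|^2$. Hence H\"older's inequality and $\ell-2$ applications of \eqref{step} give
\[
\int_{\R^3}|f|^6g^{-2}W\ll K^{10}Q^\eta\sum_\theta\int_{\R^3}|f_\theta|^2W\ll K^{10}Q^\eta T^3N^2 .
\]
The last step uses Parseval's identity in $\alpha$ on unit squares. Since $f$ and $g$ are periodic in $\alpha$, the left side is $\gg T^2\int_{\mathcal Z}|f|^6g^{-2}$.
\end{proof}

The next lemma relates the square function to lattice points near the curve.

\begin{lemma}\label{square}
If $N\le T^{1/3}$, then $g\ll N^{2+\eta}$. If $T^{1/3}<N\le T$ and $B=T^\eta$, then
\begin{equation}\label{gbound}
g(z)\ll B^7N^2\bigl(1+NT^{-1}\nu(z;B^3/N)\bigr)\qquad(z\in\mathcal Z).
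\end{equation}
\end{lemma}

\begin{proof}
In both cases, the number of intervals $\theta$ is $4Q\ll N^2$.

Suppose first that $N\le T^{1/3}$, so that $Q\asymp N^2$. We bound $f_\theta^*$ by a constant times the number of terms in $f_\theta$. Two vectors occurring in the same $f_\theta$ satisfy $|\det(v,v')|=ss'|t-t'|\ll N^2/Q\ll1$, and each vector occurs for $O(1)$ intervals $\theta$. The first assertion follows from Lemma \ref{pairs}.

Now suppose that $N>T^{1/3}$. Put $Y=Q/N\asymp(T/N)^{1/2}$, so that $1\le Y\ll N$. Write $z-m$ for $(R,\alpha-m)$. By Poisson summation, $f_\theta(z)=\sum_{m\in\Z^2}\mathcal K_\theta(z-m)$, where $\mathcal K_\theta$ is obtained from $f_\theta$ by replacing the sum over $v$ with an integral. Let $x=L_\theta z$, and substitute $v=N(\sigma,\sigma t_\theta+\xi/Q)$. By \eqref{taylor},
\[
\mathcal K_\theta(z)=\frac{N^2}Q\iint w\Bigl(\sigma,\sigma t_\theta+\frac\xi Q\Bigr)\zeta\Bigl(\frac\xi\sigma\Bigr)
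e\Bigl(x_3\sigma q_\theta\Bigl(\frac\xi\sigma\Bigr)\Bigr)e(x_1\sigma+x_2\xi)\,d\sigma\,d\xi .
\]
Define the seminorm $[z]_\theta=|x_1|+|x_2|$. Integration by parts gives, for all $z\in\R^3$,
\[
\mathcal K_\theta(z)\ll N^2Q^{-1}(1+|x_3|)^k(1+[z]_\theta)^{-k}.
\]
The coordinate $x_3$ depends only on $R$, and is $O(|R|/T)$. Thus, by \eqref{norms}, for $z\in\mathcal Z$ and $y\in\R^3$,
\[
\mathcal K_\theta(z-m+y)\ll N^2Q^{-1}(1+\|y\|_\theta)^{2k}(1+[z-m]_\theta)^{-k}.
\]
Since $K^{4k}\ll B$ by \eqref{Ksmall}, it follows that
\begin{equation}\label{fstar}
f_\theta^*(z)\ll BN^2Q^{-1}\sum_m(1+[z-m]_\theta)^{-k}.
\end{equation}

The point of $\partial\Omega$ with outer normal $(1,t)$ is $b(t)=(\gamma(t)-t\gamma'(t),\gamma'(t))$. If $d=m-\alpha-Rb(t_\theta)$, then
\begin{equation}\label{rect}
[z-m]_\theta=N|d_1+t_\theta d_2|+|d_2|/Y\gg|d|/Y .
\end{equation}
Hence the terms of the sum in \eqref{fstar} with $[z-m]_\theta>B$ contribute $O(B^{3-k}Y^2)=O(T^{-1})$. Let $\lambda_\theta$ be the number of $m$ with $[z-m]_\theta\le B$. Then
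\begin{equation}\label{glambda}
g(z)\ll N^2+B^2N^3T^{-1}\Bigl(1+\sum_\theta\lambda_\theta^2\Bigr).
\end{equation}
Let $\mu_\theta$ be the number of nonzero $n\in\Z^2$ such that
\begin{equation}\label{diffs}
|n_1+t_\theta n_2|\le2B/N,\qquad|n_2|\le2BY .
\end{equation}
Taking differences in \eqref{rect}, we find that $\lambda_\theta\le1+\mu_\theta$, and so $\lambda_\theta^2\le\lambda_\theta+2\mu_\theta^2$. We sum the two terms separately.

Suppose that $m$ is counted by $\lambda_\theta$. The gradient of $|\cdot|_\Omega$ at $Rb(t)$ is $(1,t)/\gamma(t)$, and its second derivatives are $O(1/T)$ at points of size $\asymp T$. Since $|d|\ll BY=o(T)$, Taylor's formula yields
\[
|m-\alpha|_\Omega=R+O(B/N+B^2Y^2/T)=R+O(B^2/N).
\]
Also $\gamma'(t_\theta)=(m_2-\alpha_2)/R+O(BY/T)$, and $Y/T\asymp1/Q$. As $\gamma''\gg1$, a given $m$ is counted for $O(B)$ intervals $\theta$. Therefore
\begin{equation}\label{sum1}
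\sum_\theta\lambda_\theta\ll B\,\nu(z;B^3/N).
\end{equation}

Next, $2B/N<1$, so every vector counted by $\mu_\theta$ has $n_2\ne0$ and $|n|\ll|n_2|$. Such a vector satisfies \eqref{diffs} for
\[
O\bigl(1+BQ/(N|n_2|)\bigr)=O(BY/|n_2|)
\]
intervals $\theta$. If $n$ and $n'$ satisfy \eqref{diffs} for the same $\theta$, then $|\det(n,n')|\le8B^2Y/N\ll B^2$. By Lemma \ref{pairs}, there are $O(B^3X^2)$ such pairs with $X\le\max(|n_2|,|n_2'|)<2X$. Summing over powers of two $X\le2BY$, we obtain
\begin{equation}\label{sum2}
\sum_\theta\mu_\theta^2\ll\sum_XB^3X^2\cdot\frac{BY}X\ll B^5Y^2\ll\frac{B^5T}N .
\end{equation}
Substituting \eqref{sum1} and \eqref{sum2} into \eqref{glambda}, we arrive at \eqref{gbound}.
\end{proof}

\begin{proof}[Proof of Proposition \textup{\ref{six}}]
Recall that $|F_N|^6=N^{-9}|f|^6$, and combine Lemmas \ref{refined} and \ref{square} with \eqref{Ksmall}. If $N\le T^{1/3}$, then $K^{10}Q^\eta\ll N^{3\eta}$, and the integral in \eqref{six1} is $O(TN^{-3+5\eta})$. Otherwise $K^{10}Q^\eta\ll B^2$ and $\nu(z;B^3/N)\le\nu(z;T^\eps/N)$, so the integral in \eqref{six2} is $O(B^{16}TN^{-3})$.
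\end{proof}

\section{Proof of Theorem \ref{cover}}\label{sec4}

We first use Proposition \ref{six} to show that its own denominator is rarely large.

\begin{lemma}\label{rich}
There is a constant $C_0$, depending only on $\Omega$, such that, for $\eps>0$ and $T^{-2/3}\le\delta\le1$,
\[
\meas\{z\in\mathcal Z:\nu(z;\delta)>C_0T\delta\}\ll T^{1+\eps}(T\delta)^{-3}.
\]
\end{lemma}

\begin{proof}
By \eqref{sand} and \eqref{shift}, there is a constant $C_1$ such that, for $z\in\mathcal Z$ and $\delta\le\delta'\le1$,
\begin{align}
\nu(z;\delta')&\le A_{\delta'}(R+2\delta',\alpha)-A_{\delta'}(R-3\delta',\alpha)\notag\\
&\le C_1T\delta'+2\sqrt T\,\bigl|G_{\delta'}(R+2\delta',\alpha)-G_{\delta'}(R-3\delta',\alpha)\bigr|.\label{nuG}
\end{align}
Take $C_0=C_1+3$, and let $\eta>0$ be small.

Suppose that $\nu(z;\delta)>C_0T\delta$. Let $\delta'$ be the largest of the numbers $2^j\delta\le1$, $j\ge0$, for which $\nu(z;\delta')>C_0T\delta'$. By maximality, and because $\nu(z;1)\ll T$,
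\begin{equation}\label{maximal}
\nu(z;\Delta)\ll T\Delta\qquad(\delta'\le\Delta\le1).
\end{equation}
On the other hand, \eqref{nuG} and \eqref{dy2} give $\sum_{N\le T^\eta/\delta'}N|F_N(z)|\ge\sqrt T$. Hence there is a power of two $N\le T^\eta/\delta'$ with
\begin{equation}\label{big}
|F_N(z)|\ge T^{1/2-\eta}/N,
\end{equation}
where the weight depends only on $N$ and $\delta'$. If $N>T^{1/3}$, then \eqref{maximal} applies with $\Delta=T^\eta/N$, and gives
\[
1+NT^{-1}\nu(z;T^\eta/N)\ll T^\eta .
\]

Now fix $\delta'$ and $N$. We apply Proposition \ref{six}, with $\eta$ in place of $\eps$, together with \eqref{big} and Chebyshev's inequality. The points $z$ that lead to this pair form a set of measure
\[
\ll T^{1+3\eta}N^{-3}\bigl(T^{1/2-\eta}/N\bigr)^{-6}=T^{1+9\eta}(N/T)^3\le T^{1+12\eta}(T\delta)^{-3}.
\]
There are $O(\log^2T)$ pairs $(\delta',N)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{cover}}]
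Let $\eta>0$ be small. We first show that
\begin{equation}\label{weak}
\meas\{z\in\mathcal Z:|F_N(z)|\ge V/2\}\ll TN^{-3+9\eta}(V^{-6}+N^6T^{-3}).
\end{equation}
For $N\le T^{1/3}$, this follows from \eqref{six1}. For $N>T^{1/3}$, Lemma \ref{rich} with $\delta=T^\eta/N$ shows that $\nu(z;T^\eta/N)\ll T^{1+\eta}/N$ outside a set of measure $O(T^{1+\eta}N^3T^{-3})$. By \eqref{six2}, the remaining points contribute $O(T^{1+3\eta}N^{-3}V^{-6})$. Since $T<N^3$, we obtain \eqref{weak}.

Let $z_1,\dots,z_n$ be a maximal $1/N$-separated subset of the set in the theorem. It suffices to bound $n$. Put $\omega=3/(2\eta)$. For each $i$, choose $z_i'\in\R^3$ at which $|F_N(z)|(1+N|z-z_i|)^{-\omega}$ is largest. Then $|F_N(z_i')|\ge V$. Since $F_N\ll N^{1/2}$ and $V\ge1/N$, we also have $|z_i'-z_i|\ll N^{\eta-1}$. Moreover,
\[
|F_N(z)|\le|F_N(z_i')|\,(1+N|z-z_i'|)^\omega\qquad(z\in\R^3).
\]

The frequencies of $F_N$ are $O(N)$. Hence $\nabla F_N$ is the convolution of $F_N$ with $N^4\Psi(N\,\cdot)$, for a fixed vector-valued Schwartz function $\Psi$. The last display then gives $|\nabla F_N(z)|\ll N|F_N(z_i')|$ for $|z-z_i'|\le1/N$. Therefore $|F_N|\ge V/2$ on the ball of radius $c_1/N$ about $z_i'$, for some constant $0<c_1<1$.

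These $n$ balls lie in $O(1)$ translates of $\mathcal Z$ by integer vectors in the variable $\alpha$. No point belongs to more than $O(N^{3\eta})$ of them. By periodicity and \eqref{weak},
\[
nN^{-3}\ll TN^{-3+12\eta}(V^{-6}+N^6T^{-3}).
\]
Taking $\eta\le\eps/12$ completes the proof.
\end{proof}

Projection to the $R$-axis shows that, under the hypotheses of Theorem \ref{cover},
\begin{equation}\label{proj}
\meas\Bigl\{R\in[T,2T]:\max_\alpha|F_N(R,\alpha)|\ge V\Bigr\}\ll TN^{-1+\eps}(V^{-6}+N^6T^{-3}).
\end{equation}

\section{Proofs of Theorem \ref{main} and Its Corollary}\label{sec5}

\begin{proof}[Proof of Theorem \textup{\ref{main}}]
It is enough to treat the intervals $[n,n+1]\subset[T,2T]$, where $T$ is a large power of two. Let $\eta>0$ be small, and put $c_2=(1-2^{-\eta})/4$. Suppose that
\[
|D(R,\alpha)|>V\sqrt T,\qquad T\le R\le2T,\qquad\alpha\in[0,1]^2,\qquad V\ge1/c_2 .
\]
By \eqref{sier}, $V\ll T^{1/6}$. Let $\delta=c_3V/\sqrt T$, where $c_3>0$ is a small constant. By \eqref{sand} and \eqref{shift}, $|G_\delta(R\pm\delta,\alpha)|\ge V/3$ for one choice of sign. Since $\sum_Nc_2N^{-\eta}=\frac14$, it follows from \eqref{dy1} that
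\begin{equation}\label{witness}
|F_N(R,\alpha)|\ge c_2VN^{-\eta}\quad\text{for some power of two }N\ll T^{1/2+\eta}/V .
\end{equation}
The weight here depends only on $N$, $\delta$ and the sign.

By Theorem \ref{cover}, for each $N$ and each sign, the points satisfying \eqref{witness} are covered by
\[
\ll TN^\eta\bigl(N^{6\eta}V^{-6}+N^6T^{-3}\bigr)\ll T^{1+7\eta}V^{-6}
\]
balls of radius at most $1$. The projection of each ball meets $O(1)$ intervals $[n,n+1]$. Thus $\sup_{[n,n+1]}D^*>V\sqrt T$ for only $O(T^{1+8\eta}V^{-6})$ of our intervals.

We let $V$ run through the $O(\log T)$ relevant values $2^j/c_2$. The intervals on which $D^*\le\sqrt T/c_2$ contribute $O(T^4)$ to \eqref{maineq}, and the others contribute $O(T^{4+8\eta}\log T)$.
\end{proof}

\begin{proof}[Proof of Corollary \textup{\ref{cor}}]
Each exceptional $n\in[X,2X]$ contributes at least $X^{3+6\eps}$ to \eqref{maineq} with $T=2X$. Hence there are $O(X^{1-5\eps})$ such $n$, and we sum over powers of two $X\le T$. The assertion about primes follows because there are $\gg T/\log T$ primes up to $T$.
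\end{proof}

\section{Proofs of Theorems \ref{dist} and \ref{ann}}\label{sec6}

\begin{proof}[Proof of Theorem \textup{\ref{dist}}]
To prove \eqref{tail}, we may assume that $1/c_2\le V\ll T^{1/6}$. Since $F_N\ll N^{1/2}$, the number $N$ in \eqref{witness} satisfies
\[
V^{2/(1+2\eta)}\ll N\ll T^{1/2+\eta}/V .
\]
By \eqref{proj}, the measure in \eqref{tail} is
\[
\ll T\sum_N\bigl(N^{-1+7\eta}V^{-6}+N^{5+\eta}T^{-3}\bigr)
\ll T\bigl(V^{-8+18\eta}+T^{-1/2+6\eta}V^{-5}\bigr)\ll TV^{-8+36\eta}.
\]
This proves \eqref{tail}.

We next construct $\mathcal G$. Let $\mathbb G$ be the closure of $\{(Rh(v))_{v\ne0}:R\in\R\}$ in $(\R/\Z)^{\Z^2\setminus\{0\}}$, and let $\xi=(\xi_v)$ be distributed according to Haar measure on $\mathbb G$. By Weyl's criterion, $(Rh(v))_v$ converges to $\xi$ in distribution when $R$ is uniform in $[T,2T]$ and $T\to\infty$. Put
\[
\mathcal G_N(\alpha):=\Re\sum_{v\ne0}\psi(v/N)c(v)e(\xi_v+\alpha\cdot v),
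\]
and let $\Phi_N(R,\alpha)$ be the same sum with $Rh(v)$ in place of $\xi_v$. The quantity $\max_\alpha|\mathcal G_N(\alpha)|$ is a continuous function of $\xi$. Letting $T\to\infty$ in \eqref{proj}, with $V=N^{-1/12}$, we therefore obtain
\[
\mathbb P\bigl(\max|\mathcal G_N|>N^{-1/12}\bigr)\ll N^{-1/3}.
\]
By the Borel--Cantelli lemma, $\mathcal G:=\sum_N\mathcal G_N$ almost surely converges uniformly in $\alpha$.

Fix a power of two $M$, and use \eqref{dy1} with $\delta=T^{-5/9}$, $\eta=\frac1{100}$ and $a=\pm1$. By \eqref{proj}, outside a set of $R\in[T,2T]$ of measure $O(TM^{-1/3}+T^{9/10})$, we have $\max_\alpha|F_N|\le N^{-1/12}$ for all $M<N\le T^\eta/\delta$ and both signs. For $N\le M$, we have $\Re F_N=\Phi_N+O(N^{3/2}\delta)$. Thus, outside the same set, \eqref{sand} and \eqref{shift} give
\[
\sup_\alpha\Bigl|R^{-1/2}D(R,\alpha)-\sum_{N\le M}\Phi_N(R,\alpha)\Bigr|\ll M^{-1/12}+M^{3/2}T^{-5/9}+T^{-1/18}.
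\]
The maximum and minimum of a function are Lipschitz with respect to the supremum norm. Letting first $T\to\infty$ and then $M\to\infty$, we obtain the convergence in distribution for $R\in[T,2T]$. By \eqref{tail}, the variables $(D^*(R)/\sqrt R)^p$ are uniformly integrable when $p<8$. Their means therefore converge to $\mathbb E\max|\mathcal G|^p<\infty$. Both statements pass to $[1,T]$ by dyadic subdivision.

Finally, the Fourier coefficient of $\mathcal G$ at $v\ne0$ is
\[
\tfrac12\bigl(c(v)e(\xi_v)+\overline{c(-v)}\,e(-\xi_{-v})\bigr).
\]
Since $h(v)+h(-v)>0$, its mean square is $\frac14(|c(v)|^2+|c(-v)|^2)>0$. Hence the limit in \eqref{mom} is positive.
\end{proof}

For the disc, the linear independence of the square roots of the squarefree integers \cite{bes} identifies $\mathbb G$, and we find that
\begin{equation}\label{Gdisc}
\mathcal G(\alpha)=\frac1\pi\sum_{q\ \mathrm{squarefree}}\ \sum_{l=1}^\infty\frac{r_2(ql^2;\alpha)}{(ql^2)^{3/4}}\cos\Bigl(2\pi l\vartheta_q-\frac{3\pi}4\Bigr).
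\end{equation}
Here the $\vartheta_q$ are independent and uniform on $[0,1]$, and the series is summed in the smooth dyadic blocks used above.

\begin{proof}[Proof of Theorem \textup{\ref{ann}}]
Let $S=\lceil T^{\beta/3}\rceil$, $\delta=\Delta/S$ and $\eta=\beta/24$. Call $R\in[T,2T]$ \emph{good} if
\[
|G_\delta(R+\delta,\alpha)-G_\delta(R,\alpha)|\le\sqrt T\,\delta/S\qquad\text{for all }\alpha .
\]
If $R$ is not good, then \eqref{dy2} shows that $\max_\alpha|F_N(R,\alpha)|\ge T^{1/2-\eta}/(SN)$ for some power of two $N\le T^\eta/\delta\le T^{2/3}$. By \eqref{proj}, such $R$ form a set of measure
\[
\ll T^{1+7\eta}S^6(T^\eta/\delta)^5T^{-3}\ll T^{1+12\eta-5\beta}S^{11}.
\]
Hence, for $R\in[T,2T]$ outside a set of measure
\[
O\bigl(1+T^{1+12\eta-5\beta}S^{12}\bigr)=O(T^{1-\beta/2}),
\]
all the numbers $R+j\delta$ with $-1\le j\le S$ lie in $[T,2T]$ and are good.

For such $R$ and any $\alpha$, the values $G_\delta(R+j\delta,\alpha)$, $-1\le j\le S+1$, differ from one another by $O(\sqrt T\delta)$. By \eqref{sand}, the count $A(R+\Delta,\alpha)-A(R,\alpha)$ lies between the two numbers
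\[
A_\delta(R+\Delta\pm\delta,\alpha)-A_\delta(R\mp\delta,\alpha).
\]
By \eqref{poisson} and the bound $G_\delta\ll\delta^{-1/2}$, each of these equals $2|\Omega|R\Delta+O(T\delta)$. Since $\delta\le\Delta T^{-\beta/3}$, the theorem follows.
\end{proof}

\section{Concluding Remarks and Open Questions}\label{sec7}

Theorem \ref{main} does not prove Hardy's conjecture, and it does not improve the known bound at an individual radius. The conjecture, in a form uniform in the centre, is equivalent to the validity of
\[
\sum_{n\le T}\ \sup_{n\le R\le n+1}D^*(R)^p\ll T^{1+p/2+\eps}
\]
for every $p$. We have established this for $p\le6$. Since $6$ is the critical exponent in Theorem \ref{BD}, larger values of $p$ appear to need information beyond the curvature of the boundary.

It would be interesting to remove $\eps$ from \eqref{maineq}, and to decide whether $n^{-1/2}D^*(n)$ has a limiting distribution over the integers $n$. One may also study the Bessel series for sums of $k\ge3$ squares in the same way. The critical exponent for the cone is then $2(k+1)/(k-1)$, while passing to the supremum over centres without loss calls for the exponent $2k$. A further idea is therefore needed to reach the conjectured exponent for spheres in three dimensions.

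\end{document}
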